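\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Conservative Anosov diffeomorphisms]{Conservative Anosov diffeomorphisms:
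all orbit equivalence classes and the sharp modulus of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every ergodic nonsingular transformation of a nonatomic standard probability space is
orbit equivalent to a $C^1$ Anosov diffeomorphism with the volume measure, which can be
taken arbitrarily close to any given volume preserving Anosov diffeomorphism. In
particular all Krieger types ${\rm II}_\infty$ and ${\rm III}_\lambda$,
$0\le\lambda\le1$, occur on $\TT^d$ for every $d\ge2$. We also prove that a conservative
$C^{1,\omega}$ Anosov diffeomorphism with no absolutely continuous invariant measure
exists if and only if $\int_0^1\omega(t)^2\log(1/t)\,dt/t=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which ergodic nonsingular transformations occur, up to orbit
equivalence, as $C^1$ Anosov diffeomorphisms, and exactly how regular a conservative
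Anosov diffeomorphism can be if it has no absolutely continuous invariant measure
(a.c.i.m.).

Throughout, $M$ is a closed connected Riemannian manifold with normalized volume $m$, and
ergodic properties of diffeomorphisms refer to $m$. The word \textbf{conservative} has
its ergodic theoretic meaning: every wandering set is null. A diffeomorphism is called
\emph{volume preserving} if it preserves a measure with a smooth positive density.

Gurevi\v c and Oseledec \cite{GO} showed that a conservative $C^2$ Anosov diffeomorphism
preserves a probability measure equivalent to $m$, and the same holds in class
$C^{1+\alpha}$. Kosloff \cite{K1} proved that this fails in class $C^1$. Building on the
expanding maps of Bruin and Hawkins \cite{BH}, he constructed conservative ergodic Anosov
diffeomorphisms of $\TT^2$ of Krieger type ${\rm III}_1$, which therefore have no
$\sigma$-finite a.c.i.m. In \cite{K2} he obtained examples of stable type ${\rm III}_1$
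on $\TT^d$ for all $d\ge2$ other than $d=3$. Two questions remain: which other types
occur, and where between $C^1$ and $C^{1+\alpha}$ the examples cease to exist.

Kosloff's examples are smooth models of inhomogeneous Markov measures on the golden mean
shift. Avraham-Re'em \cite{AR} proved that, under the Doeblin condition, a conservative
shift of this kind has type ${\rm II}_1$ or ${\rm III}_1$, so other types require another
source. All Krieger types do occur for Bernoulli shifts over infinite alphabets
\cite{KS,BV1}, although not all orbit equivalence classes do \cite{BV2}. Without
hyperbolicity, Hawkins \cite{Ha} constructed smooth diffeomorphisms of each type
${\rm III}_\lambda$ on every manifold of dimension at least three. Our first result says
that for $C^1$ Anosov diffeomorphisms there is no restriction.

\begin{thm}\label{thm:OE}
Let $f$ be a volume preserving $C^1$ Anosov diffeomorphism of $M$, and let $T$ be an
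invertible ergodic nonsingular transformation of a nonatomic standard probability space.
Every $C^1$ neighborhood of $f$ contains an Anosov diffeomorphism which is conservative,
ergodic and orbit equivalent to $T$.
\end{thm}

Thus every torus $\TT^d$, $d\ge2$, carries Anosov diffeomorphisms of type
${\rm II}_\infty$, of type ${\rm III}_\lambda$ for each $0<\lambda\le1$, and of type
${\rm III}_0$ with any prescribed properly ergodic associated flow.

For the second question, let $\omega$ be a concave modulus of continuity, and say that
$f$ is $C^{1,\omega}$ if a multiple of $\omega$ is a modulus of continuity of $Df$. The
natural candidate for the threshold is the Dini condition $\int_0^1\omega(t)\,dt/t<\infty$.
It gives bounded distortion, and with it an a.c.i.m.\ for expanding maps \cite{FJ} and
SRB measures for hyperbolic systems \cite{Bk,DGT}. Jenkinson and Zhao \cite{JZ} recently
showed that it is the exact threshold for Liv\v sic's theorem. For our problem the
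threshold turns out to be a different one. Put
\[
I(\omega):=\int_0^1\omega(t)^2\,\log\frac1t\,\frac{dt}{t}.
\]

\begin{thm}\label{thm:mod}
Let $\omega$ be a concave modulus of continuity.
\begin{enumerate}
\item[(i)] If $I(\omega)<\infty$, then every conservative $C^{1,\omega}$ Anosov
diffeomorphism of $M$ has an absolutely continuous invariant probability measure.
\item[(ii)] If $I(\omega)=\infty$, then every volume preserving $C^\infty$ Anosov
diffeomorphism of $M$ is a limit, in the $C^{1,\omega}$ norm, of $C^{1,\omega}$ Anosov
diffeomorphisms which are conservative, ergodic and of stable type ${\rm III}_1$. These
have no $\sigma$-finite a.c.i.m.
\end{enumerate}
\end{thm}

For example, if $\omega(t)=(\log\frac1t)^{-1}(\log\log\frac1t)^{-\beta}$ near $0$, then
conservative examples without an a.c.i.m.\ exist precisely when $\beta\le1/2$, whereas
the Dini condition fails for all $\beta\le1$. Part (ii) includes the case of $\TT^3$,
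which is not covered by \cite{K2}. The measure in part (i) is equivalent to $m$ when the
diffeomorphism is ergodic; we do not claim equivalence in general.

The examples are limits of smooth volume preserving diffeomorphisms with increasingly
oscillatory invariant densities, in the spirit of Anosov and Katok \cite{AK}. Perturbing
along tall Rokhlin towers in order to compress volume is an idea of Avila and Bochi
\cite{AB}. We combine it with corrugations of the kind introduced by Nash \cite{Na} and
with Moser's deformation argument \cite{Mo}, so that the new invariant density is known
exactly. Theorem~\ref{thm:mod}(i) is proved by a relative entropy estimate. That square
summability can take the place of summability of variations is known from the work of
Johansson and \"Oberg \cite{JO} on uniqueness of $g$-measures, where the condition is a
different one.

The paper is arranged as follows. Section~\ref{sec:prelim} contains background material
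and an outline of the method. Section~\ref{sec:pert} develops the perturbation used in
both constructions. Theorem~\ref{thm:OE} is proved in Section~\ref{sec:OE},
Theorem~\ref{thm:mod}(ii) in Section~\ref{sec:III1} and Theorem~\ref{thm:mod}(i) in
Section~\ref{sec:acip}. The appendix proves a lemma on the presentation of associated
flows.

\section{Preliminaries and an outline of the method}\label{sec:prelim}

We write $u=v\pm\epsilon$ for $|u-v|\le\epsilon$, and $u=e^{\pm\epsilon}v$ for
$e^{-\epsilon}v\le u\le e^\epsilon v$.

\subsection{Nonsingular ergodic theory}\label{ss:ns}

General references are \cite{Aa,DS}. Let $T$ be an invertible nonsingular transformation
of a nonatomic standard probability space $(X,m)$, and let $T'=d(m\circ T)/dm$. By Hopf's
criterion, $T$ is conservative if and only if $\sum_{n\ge0}(T^n)'=\infty$ a.e. If $T$ is
ergodic, it is conservative. The \emph{Maharam extension}
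\[
\tilde T(x,s)=(Tx,\,s-\log T'(x))
\]
preserves $d\tilde m=e^s\,dm\,ds$ on $X\times\RR$. Let $\cI_T$ be its $\sigma$-algebra of
invariant sets. The action on $L^\infty(\cI_T)$ of the translations in $s$ is the
\emph{associated flow} of $T$. It is ergodic if and only if $T$ is.

An ergodic $T$ is of type ${\rm II}_1$ or ${\rm II}_\infty$ if it preserves a finite,
respectively infinite $\sigma$-finite, measure equivalent to $m$. Otherwise it is of type
${\rm III}$, and has no $\sigma$-finite a.c.i.m. It is of type ${\rm III}_1$ if $\tilde T$
is ergodic, and of \emph{stable} type ${\rm III}_1$ if $\tilde T$ is weakly mixing. The
latter means that all $L^\infty$ eigenfunctions of $\tilde T$ are constant
\cite[\S2.7]{Aa}. Two transformations are \emph{orbit equivalent} if there is a measure
class preserving isomorphism taking orbits onto orbits. By the theorems of Dye and Krieger
\cite{Kr,DS}, each of the types ${\rm II}_1$ and ${\rm II}_\infty$ is a single orbit
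equivalence class, and an ergodic transformation is orbit equivalent to a given type
${\rm III}$ transformation if and only if their associated flows are isomorphic.

If $T$ preserves $e^Um$, then
\begin{equation}\label{eq:cob}
-\log(T^k)'=U\circ T^k-U .
\end{equation}
In that case $\tilde T=T\times{\rm id}$ in the coordinates $(x,s-U(x))$, and $\tilde m$
is the product of $e^Um$ and $e^sds$ in these coordinates.

We use the following presentation of associated flows. Let $Y_n$, $n\ge1$, be finite
sets, let $\lambda$ be the product of the uniform measures on $Y=\prod Y_n$, and let
$w_n:Y_n\times Y_{n+1}\to\RR$. On $(Y\times\RR,\lambda\times ds)$ put
\begin{equation}\label{eq:G}
W_n(y)=\sum_{k=1}^nw_k(y_k,y_{k+1}),\qquad
\cG_n=\sigma\bigl(s-W_n(y),\,y_{n+1},y_{n+2},\dots\bigr),\qquad \cI=\bigcap_n\cG_n .
\end{equation}
The $\sigma$-algebras $\cG_n$ decrease, and they do not change when constants are added
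to the $w_n$.

\begin{lem}\label{lem:flow}
For every ergodic $T$ there are $Y_n$ and $w_n$ such that the translation flow on
$L^\infty(\cI)$ is isomorphic to the associated flow of $T$.
\end{lem}

This is a form of the known fact that every ergodic flow is the Mackey range of a cocycle
over a probability preserving transformation, see \cite{GS}. A proof is given in the
appendix.

\subsection{Anosov diffeomorphisms}\label{ss:anosov}

We embed $M$ in a Euclidean space and regard maps of $M$ as vector valued functions. The
$C^r$ norm, computed in a fixed finite atlas, is denoted by $\|\cdot\|_r$, and integral
norms are written $\|\cdot\|_{L^1}$. A \emph{modulus} is a continuous nondecreasing
concave function $\omega$ on $[0,\infty)$ which vanishes exactly at $0$. Then
$\omega(t)/t$ is nonincreasing. We put
$\|u\|_{1,\omega}=\|u\|_1+\sup_{x\ne y}|Du(x)-Du(y)|/\omega(d(x,y))$. Since
$I(\omega)=\int_0^\infty s\,\omega(e^{-s})^2ds$, monotonicity shows that for any $c>0$
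and $L>1$,
\begin{equation}\label{eq:cond}
I(\omega)<\infty\iff\sum_{j\ge1}\bigl(L^j\omega(e^{-cL^j})\bigr)^2<\infty .
\end{equation}

A diffeomorphism $f$ is \emph{Anosov} if $TM=E^s\oplus E^u$, where the two bundles are
invariant and are uniformly contracted by $Df$ and $Df^{-1}$ respectively. Such an $f$ has
an open $C^1$ neighborhood $\cU$ of Anosov diffeomorphisms on which the following hold
with uniform constants \cite[Chapters 6 and 18]{KH}.
\begin{itemize}
\item The hyperbolicity estimates hold, and $\|Dg^{\pm1}\|\le\Lambda$.
\item $g=h_gfh_g^{-1}$ for a homeomorphism $h_g$ with $\|h_g-{\rm id}\|_0\le C\|g-f\|_0$.
\item $g^k$ has at most $e^{Ck}$ fixed points. If $r$ is small and $d(g^kx,x)\le r$, then
one of them is within $Cr$ of $x$.
\end{itemize}
Unless stated otherwise, $C$ denotes constants which depend only on $M$ and $\cU$. Let
$\cS$ be the set of volume preserving $C^\infty$ elements of $\cU$; the invariant density
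may depend on the element. Each $g\in\cS$ is mixing for its smooth invariant measure
\cite{AS,Bo}.

\subsection{Relative entropy}

For probability vectors let $\HH(p\|q)=\sum p_i\log(p_i/q_i)$. It is nonnegative and
convex in $p$.

\begin{lem}\label{lem:KL}
If $p,q,q'$ are probability vectors and $q_i'=e^{\pm\gamma}q_i>0$ for all $i$, then
$\HH(p\|q')\ge\frac34\HH(p\|q)-2\gamma^2$.
\end{lem}

\begin{proof}
Let $u=\log(q'/q)$, so that $|u|\le\gamma$ and $E_qu\le0$. Jensen's inequality and
Hoeffding's lemma give $4E_pu\le\HH(p\|q)+\log E_qe^{4u}\le\HH(p\|q)+8\gamma^2$. Finally
$\HH(p\|q')=\HH(p\|q)-E_pu$.
\end{proof}

\subsection{Outline of the method}

Let $g\in\cS$. On a Rokhlin tower of height about $N$ we take a function $\Theta$ which
is constant along orbits, and multiply the invariant density by a function of
$\Theta/\delta$ whose amplitude grows slowly from $0$ to $c$ and then returns to $0$. We
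show that the new measure is preserved by a perturbation of $g$ of $C^1$ size about $c/N$.
Its $C^0$ size tends to zero with $\delta$. This freedom lets us prescribe the
Radon--Nikodym cocycle of a limit of such perturbations, which gives
Theorem~\ref{thm:OE}.

One may take $\delta=e^{-CN}$. In class $C^{1,\omega}$ the amplitude available at time
scale $N$ is then $c_N\approx N\omega(e^{-CN})$. Along a geometric sequence of scales the
oscillations are almost independent, so their product degenerates when
$\sum c_N^2=\infty$. By \eqref{eq:cond} this is the condition $I(\omega)=\infty$.
Conversely, we show that for any conservative $C^{1,\omega}$ Anosov diffeomorphism, the
entropy of a suitable invariant measure relative to volume is controlled by the same
series.

\section{Perturbations with an oscillating invariant density}\label{sec:pert}

\subsection{Smooth towers}

\begin{defn}
A \emph{tower} for $g\in\cS$ consists of a smooth function $\tau:M\to[0,1]$ and a smooth
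function $\Theta$ without critical points on an open set $O$, such that
$\Theta\circ g=\Theta$ on an open set $O'\subset O\cap g^{-1}O$ which contains
$\supp\tau\cup g^{-1}\supp\tau$.
\end{defn}

\begin{lem}\label{lem:tower}
For every $\eta\in(0,1)$ there is $K=K(\eta)\ge2$ with the following property. If $N\ge K$
is an integer, $g\in\cS$ and $\|g^{\pm1}\|_5\le e^N$, then $g$ has a tower with
\[
|\tau\circ g-\tau|\le\frac1N,\qquad m(\tau=1)\ge1-\eta,\qquad
\|\tau\|_5,\ \|\Theta\|_5,\ \sup_O|\nabla\Theta|^{-1}\le e^{KN}.
\]
\end{lem}

\begin{proof}
Put $N'=12N$ and $p=\eta/(12N')$. Choose an even integer $H$ with $2N'+2\le H\le C(\eta)N$
and $(1-p)^{H/2-N'-1}\le\eta/4$. Let $r=e^{-C_0H}$, where $C_0$ is a large constant.
Subdivide the simplices of a smooth triangulation by a cubical grid. This gives finitely
many disjoint open \emph{cells} of diameter at most $r$, each in one of finitely many
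fixed charts, such that the $r^2$-neighborhood of the complement $Z$ of their union has
measure at most $Cr$.

Call $x$ \emph{regular} if the points $g^lx$, $|l|\le2H$, lie in distinct cells and at
distance at least $r^2$ from $Z$. If $x$ is not regular, one of these points is within
$r^2$ of $Z$ or within $Cr$ of a periodic point of period at most $4H$. The Jacobians of
the $g^l$ and the number of such periodic points are at most $e^{CH}$. So the nonregular
points have measure at most $e^{CH}r\le\eta/2$, if $C_0$ and $N$ are large.

Mark the cells independently with probability $p$, and let $F$ be the union of the marked
cells. Call a regular point $x$ \emph{good} if $g^lx\notin F$ for $|l|\le N'+1$ and
$g^lx\in F$ for some $-H/2\le l<-N'-1$. A regular point is good with probability at least
$1-(2N'+3)p-\eta/4\ge1-\eta/2$. By Fubini's theorem we can fix a marking for which the
good points have measure at least $1-\eta$.

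Let $O$ be the set of $x$ such that $g^{-k}x\notin Z$ for all $0\le k\le H$ and
$g^{-k}x\in F$ for some such $k$. The least such $k=k(x)$ is locally constant on the open
set $O$. Define $\Theta(x)$ as the first coordinate of $g^{-k(x)}x$ in the chart of its
cell. On the open set $O'=\{x\in O\cap g^{-1}O:gx\notin F\}$ we have $k(gx)=k(x)+1$, hence
$\Theta\circ g=\Theta$. The chain rule and induction on the order of the derivative give
$\|g^{-k}\|_5\le C^{k+1}e^{4N}$. Also $|\nabla\Theta|\ge C^{-1}\Lambda^{-H}$. This proves
the bounds on $\Theta$.

Now set
\[
\chi(x)=\min\{1,\,r^{-3}d(x,M\setminus O')\},\qquad
\tau_0(x)=\min_{k\in\ZZ}\bigl(\chi(g^kx)+|k|/N'\bigr).
\]
Then $|\tau_0\circ g-\tau_0|\le1/N'$. Only $|k|\le N'$ matter in the minimum, so $\tau_0$
is $e^{CH}$-Lipschitz. If $\tau_0(x)>1/4$, then $x$ and $g^{-1}x$ are in $O'$. Suppose
that $x$ is good, $|k|\le N'$ and $d(z,g^kx)<r^3$. As $\Lambda^Hr^3<r^2$, the points
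$g^iz$ and $g^{k+i}x$ are in the same cell for $-H\le i\le1$, and therefore $z\in O'$.
Hence $\tau_0=1$ at good points.

Mollify $\tau_0$ to get $\tau_1$ with $|\tau_1-\tau_0|\le1/N'$ and
$\|\tau_1\|_5\le e^{CH}$. Let $\zeta:\RR\to[0,1]$ be a fixed smooth function with
$|\zeta'|\le4$, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Then
$\tau=\zeta\circ\tau_1$ has the required properties.
\end{proof}

Given a tower, put $\bn=\nabla\Theta/|\nabla\Theta|^2$. For a function $G$ on
$M\times\TT$ and $\delta>0$ write
\[
G^\delta(x)=G(x,\Theta(x)/\delta).
\]
We use this only when $G$ is constant for $x$ outside a compact subset of $O$, and extend
$G^\delta$ to $M$ by that constant. If $G$ has mean zero in $\theta\in\TT$, then
$\partial_\theta^{-1}G$ denotes its primitive in $\theta$ with mean zero.

For $G$ of class $C^1$ let $G_0=G-\int G\,d\theta$. The divergence of
$\delta(\partial_\theta^{-1}G_0)^\delta\bn$ is $G_0^\delta\pm C\delta\|G\|_1\|\bn\|_1$,
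and it has integral zero. Thus
\begin{equation}\label{eq:avg}
\int G^\delta\,dm=\iint G\,d\theta\,dm\pm C\delta\|G\|_1\|\bn\|_1 .
\end{equation}
By approximation, for every Borel set $E\subset\supp\tau$ and every arc $I\subset\TT$,
\begin{equation}\label{eq:equi}
m\bigl(E\cap\{\Theta/\delta\in I\}\bigr)\longrightarrow m(E)|I|\qquad(\delta\to0).
\end{equation}

\subsection{Realization of the change of measure}

A \emph{profile} over a tower is a smooth function $P:M\times\TT\to(0,\infty)$ such that
$\int P(x,\theta)\,d\theta=1$ for all $x$, and $P(x,\cdot)=1$ whenever $\tau(x)=0$.

\begin{prop}\label{prop:pert}
There is a constant $\fa\ge6$, depending only on $M$ and $\cU$, with the following
property. Let $g\in\cS$ preserve $\varrho m$, and let $P$ be a profile over a tower for
$g$. Let $\Gamma\ge1$ bound $1/P$ and $|\partial_\theta P|$, and assume that
\[
\epsilon:=\sup_{x,\theta}|P(gx,\theta)-P(x,\theta)|\le\Gamma^{-3}.
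\]
Let $R\ge2$ bound the $C^5$ norms of $g^{\pm1},\varrho,\Theta,P$ and the suprema of
$1/\varrho$, $1/P$, $1/|\nabla\Theta|$. Then for every $\delta\le R^{-\fa}$ there is a
$C^\infty$ diffeomorphism $g_\delta$ which preserves $P^\delta\varrho m$ and satisfies:
\begin{enumerate}
\item[(a)] $\|g_\delta-g\|_0\le\delta^{1/2}$ and
$\|g_\delta-g\|_1\le\fa\Gamma^3\epsilon+\delta^{1/3}$.
\item[(b)] $\|g_\delta^{\pm1}\|_5$, $\|P^\delta\varrho\|_5$ and
$\|1/(P^\delta\varrho)\|_0$ are at most $\delta^{-\fa}$.
\item[(c)] Fix $k\ge0$ and $\beta>0$. As $\delta\to0$,
\[
|\log P^\delta(g_\delta^kx)-\log P^\delta(x)|
\le2\Gamma^3\|P(g^kx,\cdot)-P(x,\cdot)\|_0+o(1),
\]
uniformly in those $x$ for which $\tau(g^lx)\ge\beta$ for all $0\le l\le k$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0\le t\le1$ put $P_t(x,\theta)=(1-t)P(x,\theta)+tP(gx,\theta)$, and let
$B=\partial_\theta^{-1}(P_0-P_1)$. By the definition of a tower,
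$P_1^\delta=P^\delta\circ g$. Hence $\varrho(P_0-P_1)^\delta$ has integral zero, and there
is a smooth function $u$ with
\[
\Delta u=\varrho\,(P_0-P_1)^\delta .
\]
Let $X_t=\nabla u/(\varrho P_t^\delta)$, and let $\Psi$ be the time one map of this time
dependent vector field. Since
$\partial_t(\varrho P_t^\delta)+\dv(\varrho P_t^\delta X_t)=0$, the map $\Psi$ sends
$P^\delta\varrho m$ to $(P^\delta\circ g)\varrho m$. Therefore $g_\delta:=g\circ\Psi$
preserves $P^\delta\varrho m$.

To estimate $X_t$ we solve the equation approximately. With
$\mathcal L=2\nabla\Theta\cdot\nabla_x+\Delta\Theta$,
\[
\Delta(G^\delta)=\bigl(\delta^{-2}|\nabla\Theta|^2\partial_\theta^2G
+\delta^{-1}\mathcal L\partial_\theta G+\Delta_xG\bigr)^\delta .
\]
Take $G_1=\varrho|\nabla\Theta|^{-2}\partial_\theta^{-1}B$,
$G_2=-|\nabla\Theta|^{-2}\mathcal L\partial_\theta^{-1}G_1$ and
$u_0=(\delta^2G_1+\delta^3G_2)^\delta$. The terms of order $\delta$ cancel, and
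\[
\Delta(u_0-u)=\delta^2E^\delta,\qquad
E=\Delta_xG_1+\mathcal L\partial_\theta G_2+\delta\Delta_xG_2 .
\]
The function $E$ involves at most four derivatives of the data, so $\|E\|_1\le R^C$. Thus
the $C^{1/2}$ norm of $E^\delta$ is at most $R^C\delta^{-1/2}$, and the Schauder estimate
gives $\|\nabla(u-u_0)\|_1\le R^C\delta^{3/2}$. Moreover
$\nabla u_0-\delta\varrho B^\delta\bn$ has $C^0$ norm at most $R^C\delta^2$ and $C^1$ norm
at most $R^C\delta$. Finally $1/(\varrho P_t^\delta)$ has $C^0$ norm at most $R^C$ and
$C^1$ norm at most $R^C/\delta$. Altogether,
\begin{equation}\label{eq:X}
X_t=\delta\,(B/P_t)^\delta\,\bn+X_t',\qquad
\|X_t'\|_0\le R^C\delta^{3/2},\quad\|X_t'\|_1\le R^C\delta^{1/2}.
\end{equation}

(a) We have $\|X_t\|_0\le R^C\delta$. Up to an error $R^C\delta^{1/2}$, the derivative of
$X_t$ is $(\partial_\theta(B/P_t))^\delta\,\bn\otimes d\Theta$. Here $\bn\otimes d\Theta$
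is an orthogonal projection and $|\partial_\theta(B/P_t)|\le2\Gamma^3\epsilon$. For $\fa$
large, $\|X_t\|_1$ is therefore bounded by a constant, and Gronwall's inequality gives
\[
\|\Psi-{\rm id}\|_0\le R^C\delta,\qquad
\|\Psi-{\rm id}\|_1\le C\Gamma^3\epsilon+R^C\delta^{1/2}.
\]
Now (a) follows from
$\|g\circ\Psi-g\|_1\le C\|\Psi-{\rm id}\|_1+C\|g\|_2\|\Psi-{\rm id}\|_0$.

(b) The Schauder estimate also gives $\|\nabla u\|_5\le C\|\Delta u\|_5\le(R/\delta)^C$,
so $\|X_t\|_5\le(R/\delta)^C$. As $\|X_t\|_1$ is bounded, the variational equations bound
$\|\Psi^{\pm1}\|_5$ by a polynomial in $\sup_t\|X_t\|_5$. This proves the bound on
$g_\delta^{\pm1}$. The bounds on the density are immediate.

(c) For $\theta\in\RR$ put $Q_t(x,\theta)=\theta+\partial_\theta^{-1}(P_t-1)(x,\theta)$.
Then $\partial_\theta Q_t=P_t$ and $\partial_tQ_t=-B$. Let $x_t$ be a trajectory of $X_t$
with $\tau(x_0)\ge\beta/2$. For small $\delta$ it stays in $\supp\tau$. By \eqref{eq:X},
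$\theta_t=\Theta(x_t)/\delta$ satisfies
$\dot\theta_t=(B/P_t)(x_t,\theta_t)+O(\delta^{1/2})$, so that
$\frac{d}{dt}Q_t(x_t,\theta_t)=O(\delta^{1/2})$. Since
$Q_1(x,\theta)=Q_0(gx,\theta)$ and $\Theta\circ g=\Theta$ on $\supp\tau$, the function
$Q_0(x,\Theta(x)/\delta)$ changes by $O(\delta^{1/2})$ from $x_0$ to $g_\delta x_0$.

Let $x$ be as in (c), and put $x'=g_\delta^kx$, $\theta=\Theta(x)/\delta$ and
$\theta'=\Theta(x')/\delta$. Applying the above $k$ times gives
$Q_0(x',\theta')=Q_0(x,\theta)+o(1)$. Let $z=\|P(x',\cdot)-P(x,\cdot)\|_0$. Since
$|Q_0(x',\cdot)-Q_0(x,\cdot)|\le z$ and $\partial_\theta Q_0\ge1/\Gamma$, we get
$|\theta'-\theta|\le\Gamma z+o(1)$. Hence
$|\log P(x',\theta')-\log P(x,\theta)|\le\Gamma(z+\Gamma^2z)+o(1)$. As $x'\to g^kx$
uniformly, (c) follows.
\end{proof}

\section{Anosov diffeomorphisms in every orbit equivalence class}\label{sec:OE}

Let $f$ be as in Theorem~\ref{thm:OE}, and take $\cU$ inside the given neighborhood. After
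a change of metric, $f$ preserves $m$. By Avila's theorem \cite{Av}, the $C^\infty$
diffeomorphisms preserving $m$ are $C^1$ dense among the $C^1$ ones. So there is
$g_0\in\cS$ which preserves $m$. Fix $\epsilon_0\in(0,1)$ such that the closed $C^1$ ball
of radius $\epsilon_0$ about $g_0$ lies in $\cU$.

Let $Y_n$ and $w_n$ be as in \eqref{eq:G}, with the flow on $L^\infty(\cI)$ ergodic. We
will construct $g\in\cU$ with this associated flow. Subtracting constants, we assume that
$w_n\le-1$.

\subsection{Slowly varying labels}

A \emph{labelling} of level $n$ is a family $a_n=(a_{n,i})_{i\in Y_n}$ of smooth
nonnegative functions on $M$ with sum at most $1$. We measure its values in the $\ell^1$
norm. Put $D_n=\bigcup_i\{a_{n,i}=1\}$. Define $y_n:M\to Y_n$ to be $i$ on
$\{a_{n,i}=1\}$ and some fixed element off $D_n$.

\begin{lem}\label{lem:label}
Let $h\in\cS$, $\epsilon>0$ and $y_1,\dots,y_{n-1}$ be given. There is a labelling $a_n$
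such that $|a_n\circ h-a_n|<\epsilon$, $m(D_n)>1-2^{-n}$, and the law of $(y_1,\dots,y_n)$
under $m$ is within $2^{-n}$, in total variation, of the product of the law of
$(y_1,\dots,y_{n-1})$ with the uniform measure on $Y_n$.
\end{lem}

\begin{proof}
Take a tower for $h$ from Lemma~\ref{lem:tower}, with $\eta$ small and $1/N<\epsilon$. Let
$\beta_i:\TT\to[0,1]$, $i\in Y_n$, be smooth functions with disjoint supports, each equal
to $1$ on an arc of length $(1-\eta)/|Y_n|$. Put $a_{n,i}=\tau\,\beta_i(\Theta/\delta)$.
Then $|a_n\circ h-a_n|\le|\tau\circ h-\tau|$. The other properties follow from
\eqref{eq:equi} when $\eta$, and then $\delta$, are small enough.
\end{proof}

\subsection{The inductive construction}

We first fix some data. For $i\in Y_n$ and $j\in Y_{n+1}$, let $p^n_{ij}$ be a smooth
probability density on $\TT$ with $p^n_{ij}\ge e^{w_n(i,j)}$, and with equality on the arc
$[0,1-2^{-n}]$. Let $\Gamma_n\ge1$ bound $p^n_{ij}$, $1/p^n_{ij}$ and $|(p^n_{ij})'|$ for
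all $i,j$. Choose a decreasing sequence $\epsilon_n>0$ with
\[
10\,\fa\,\Gamma_n^4\epsilon_n\le2^{-n}\epsilon_0\qquad(n\ge1).
\]
Let $\varphi_1,\varphi_2,\dots$ be real functions in $C_c(M\times\RR)$ which are dense in
real $L^1(\tilde m)$.

Put $U_0=0$ and $L_0=1$, and take $a_1$ from Lemma~\ref{lem:label} with $h=g_0$ and
$\epsilon=\epsilon_1$. At the start of stage $n\ge1$ we have a map $g_{n-1}\in\cS$
preserving $e^{U_{n-1}}m$ with $\int e^{U_{n-1}}dm>1/2$, an integer $L_{n-1}$, and
labellings $a_1,\dots,a_n$, such that
\begin{equation}\label{eq:ind}
|a_n\circ g_{n-1}-a_n|<\epsilon_n/L_{n-1}.
\end{equation}

\textbf{Choice of $L_n$:} Let $\cE_n$ be a finite Borel partition of $M$ which has the
nonempty sets $\{a_{n,i}=1\}$ among its atoms, and such that $a_n$ varies by at most
$\epsilon_n$ on each atom. Let $\mu$ be the normalization of $e^{U_{n-1}}m$. Set
$\kappa_{n,k}(x)=1/\mu(E)$ if $x$ and $g_{n-1}^kx$ lie in the same atom $E$ and
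$\mu(E)>0$, and $\kappa_{n,k}(x)=0$ otherwise. For $h\in\cU$ define
\[
A_n^h\varphi=\frac1{L_n}\sum_{k=0}^{L_n-1}\kappa_{n,k}\cdot\varphi\circ\tilde h^k,\qquad
J_n^h=\frac1{L_n}\sum_{k=0}^{L_n-1}\kappa_{n,k}\circ h^{-k}.
\]
For every bounded $\tilde h$-invariant function $\Phi$,
\begin{equation}\label{eq:dual}
\int\Phi\,A_n^h\varphi\,d\tilde m=\int\Phi\,\varphi\,J_n^h\,d\tilde m .
\end{equation}
Let $\EE_n$ be the conditional expectation, for $\tilde m$, given $\cE_n$ and
$s-U_{n-1}(x)$. Apply the ergodic theorem for $g_{n-1}$ in the coordinates following
\eqref{eq:cob}. It allows us to choose $L_n\ge L_{n-1}$ such that
\begin{equation}\label{eq:erg}
\|A_n^{g_{n-1}}\varphi_l-\EE_n\varphi_l\|_{L^1}<\frac1n\quad(l\le n),\qquad
\|J_n^{g_{n-1}}-1\|_{L^1(m)}<\frac1n .
\end{equation}

\textbf{Choice of $r_n$:} Choose $r_n>0$, with $r_n\le r_{n-1}/2$ if $n>1$, such that
every $h\in\cU$ with $\|h-g_{n-1}\|_0\le r_n$ satisfies
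\begin{equation}\label{eq:r}
\begin{gathered}
\|J_n^h-1\|_{L^1(m)}<\frac1n,\qquad\|h^k-g_{n-1}^k\|_0\le\frac1n\quad(0\le k\le L_n),\\
|U_{n-1}\circ h-U_{n-1}\circ g_{n-1}|\le\frac1n,\qquad|a_n\circ h-a_n|<1 .
\end{gathered}
\end{equation}
For the first condition, approximate $\kappa_{n,k}$ in $L^1$ by continuous functions and
use that the Jacobians of $h^{\pm k}$ are bounded uniformly on $\cU$.

\textbf{Choice of $a_{n+1}$ and of the profile:} Take $a_{n+1}$ from
Lemma~\ref{lem:label} with $h=g_{n-1}$ and $\epsilon=\epsilon_{n+1}/L_n$. Take a tower for
$g_{n-1}$ with $|\tau\circ g_{n-1}-\tau|\le\epsilon_n/L_n$ and $m(\tau=1)>1-2^{-n}$. Put
\[
P(x,\theta)=1+\tau(x)\sum_{i,j}a_{n,i}(x)\,a_{n+1,j}(x)\,\bigl(p^n_{ij}(\theta)-1\bigr).
\]
Each $P(x,\cdot)$ is a convex combination of $1$ and the $p^n_{ij}$, and
\begin{equation}\label{eq:P}
\|P(x,\cdot)-P(x',\cdot)\|_0\le\Gamma_n\bigl(|\tau(x)-\tau(x')|+|a_n(x)-a_n(x')|
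+|a_{n+1}(x)-a_{n+1}(x')|\bigr).
\end{equation}
So Proposition~\ref{prop:pert} applies to $g_{n-1}$ and $P$, with $\Gamma=\Gamma_n$ and
$\epsilon\le3\Gamma_n\epsilon_n$.

\textbf{Choice of $g_n$:} Let $g_n$ be the resulting diffeomorphism, and put
$v_n=\log P^\delta$ and $U_n=U_{n-1}+v_n$. Call a pair $(x,k)$ \emph{$n$-admissible} if
$0\le k\le L_n$ and $|a_n(g_{n-1}^kx)-a_n(x)|\le\epsilon_n$. We take $\delta$ so small
that \eqref{eq:ind} holds for $n+1$, that $\int e^{U_n}dm>1/2$, and that
\begin{gather}
\|g_n-g_{n-1}\|_0\le r_n/2,\qquad\|g_n-g_{n-1}\|_1\le2^{-n}\epsilon_0,\label{eq:close}\\
m\bigl(v_n\ne w_n(y_n,y_{n+1})\bigr)\le2^{2-n},\label{eq:vw}\\
|\log(g_n^k)'(x)-\log(g_{n-1}^k)'(x)|\le2^{-n}\quad\text{for all $n$-admissible }(x,k).
\label{eq:adm}
\end{gather}
The first two requirements and \eqref{eq:close} can be met by
Proposition~\ref{prop:pert}(a) and \eqref{eq:avg}. For \eqref{eq:vw}, note that
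$v_n=w_n(y_n,y_{n+1})$ at the points of $\{\tau=1\}\cap D_n\cap D_{n+1}$ where
$\Theta/\delta\in[0,1-2^{-n}]$ modulo $1$, and use \eqref{eq:equi}.

For \eqref{eq:adm}, let $(x,k)$ be $n$-admissible. If $\tau(x)\ge2\epsilon_n$, then
$\tau(g_{n-1}^lx)\ge\epsilon_n$ for $0\le l\le k$. Proposition~\ref{prop:pert}(c) and
\eqref{eq:P} then give
\[
|v_n(g_n^kx)-v_n(x)|\le6\Gamma_n^4\epsilon_n+o(1).
\]
If $\tau(x)<2\epsilon_n$, then $\tau(g_n^kx)\le3\epsilon_n+o(1)$, and the same bound
follows from $|v_n|\le\Gamma_n^2\tau$. In addition
$U_{n-1}\circ g_n^k\to U_{n-1}\circ g_{n-1}^k$ as $\delta\to0$. All of this is uniform in
$(x,k)$, so \eqref{eq:adm} follows from \eqref{eq:cob}. This completes stage $n$.

By \eqref{eq:close}, the $g_n$ converge in $C^1$ to some $g\in\cU$, and \eqref{eq:r} holds
with $h=g$ for every $n$.

\subsection{The associated flow of the limit}

Let $y=(y_n)_{n\ge1}:M\to Y$. Multiply the law of $(y_1,\dots,y_n)$ by the uniform
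measures on the remaining coordinates. By Lemma~\ref{lem:label} the resulting measures on
$Y$ form a Cauchy sequence in total variation, and the limit is $y_*m$. Each of them is
absolutely continuous with respect to $\lambda$, hence $y_*m\ll\lambda$.

By \eqref{eq:vw} and the Borel--Cantelli lemma there is a measurable $b:M\to\RR$ such
that, for a.e.\ $x$ and all large $n$,
\begin{equation}\label{eq:b}
x\in D_n\qquad\text{and}\qquad U_n(x)=W_n(y(x))+b(x).
\end{equation}
Since $g$ is nonsingular, the same holds at $gx$. The last condition in \eqref{eq:r} then
shows that $y_n(gx)=y_n(x)$ for all large $n$. The third condition and \eqref{eq:cob} give
\begin{equation}\label{eq:RN}
\begin{split}
-\log g'(x)&=\lim_n\bigl(U_n(gx)-U_n(x)\bigr)\\
&=b(gx)-b(x)+\lim_n\bigl(W_n(y(gx))-W_n(y(x))\bigr),
\end{split}
\end{equation}
where the last sequence is eventually constant. Define $\Pi(x,s)=(y(x),s-b(x))$.

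\begin{prop}\label{prop:flow}
The map $\Psi\mapsto\Psi\circ\Pi$ is an isomorphism from $L^\infty(\cI)$ onto
$L^\infty(\cI_g)$ which commutes with translations.
\end{prop}

\begin{proof}
Since $y_*m\ll\lambda$, composition with $\Pi$ is a well defined weak$^*$ continuous
homomorphism on $L^\infty(Y\times\RR)$, and it commutes with translations. By
\eqref{eq:RN}, the generators of $\cG_n$ take the same values at $\Pi(x,s)$ and at
$\Pi(\tilde g(x,s))$ for all large $n$. So $L^\infty(\cI)$ is mapped into
$L^\infty(\cI_g)$. The kernel is a translation invariant, weak$^*$ closed, proper ideal of
$L^\infty(\cI)$. It is trivial because the flow is ergodic.

The image of the real unit ball of $L^\infty(\cI)$ is convex and weak$^*$ compact. By the
Hahn--Banach theorem, surjectivity follows if for every $\varphi=\varphi_l$ and every real
$\Phi$ in the unit ball of $L^\infty(\cI_g)$ we find a real $\Psi$ in the unit ball of
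$L^\infty(\cI)$ with
\begin{equation}\label{eq:HB}
\int\varphi\,\Phi\,d\tilde m\le\int\varphi\cdot\Psi\circ\Pi\,d\tilde m .
\end{equation}

Suppose that $k<L_n$ and $\kappa_{n,k}(x)\ne0$. Then $(x,k)$ is $n$-admissible by the
choice of $\cE_n$. It is $n'$-admissible for all $n'>n$ by \eqref{eq:ind}. By
\eqref{eq:adm} and \eqref{eq:r}, the points $\tilde g^k(x,s)$ and $\tilde g_{n-1}^k(x,s)$
differ by at most $1/n$ in the first coordinate and by at most $2^{1-n}$ in the second.
Choose $s_0$ with $\supp\varphi\subset M\times[-s_0,s_0]$, and let $\chi$ be the indicator
of $M\times[-s_0-1,s_0+1]$. By uniform continuity of $\varphi$,
\[
|A_n^g\varphi-A_n^{g_{n-1}}\varphi|\le o(1)\,A_n^{g_{n-1}}\chi\qquad(n\to\infty).
\]
The integrals of $A_n^{g_{n-1}}\chi$ are bounded, by \eqref{eq:dual} and \eqref{eq:erg}.
Therefore $\|A_n^g\varphi-\EE_n\varphi\|_{L^1}\to0$. Let $\Phi_n$ be the sign of
$\EE_n\varphi$. From \eqref{eq:r} and \eqref{eq:dual} we obtain
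\[
\int\varphi\,\Phi\,d\tilde m=\int\Phi\,A_n^g\varphi\,d\tilde m+o(1)
\le\|\EE_n\varphi\|_{L^1}+o(1)=\int\varphi\,\Phi_n\,d\tilde m+o(1).
\]

On $D_n\times\RR$ we can write $\Phi_n(x,s)=F_n(y_n(x),s-U_{n-1}(x))$ with $F_n$ Borel and
$|F_n|\le1$. The function $\Psi_n(y,s)=F_n(y_n,s-W_{n-1}(y))$ is $\cG_{n-1}$-measurable.
By \eqref{eq:b}, $\Phi_n-\Psi_n\circ\Pi\to0$ a.e. Any weak$^*$ limit point $\Psi$ of the
$\Psi_n$ is $\cI$-measurable and satisfies \eqref{eq:HB}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OE}]
If $T$ is of type ${\rm II}_1$, take $g=g_0$. If $T$ is of type ${\rm III}$, apply the
construction to the data given by Lemma~\ref{lem:flow}. By Proposition~\ref{prop:flow},
$g$ and $T$ have isomorphic associated flows. Hence $g$ is ergodic and conservative, and
it is orbit equivalent to $T$ by Krieger's theorem.

If $T$ is of type ${\rm II}_\infty$, let each $Y_n$ be a single point and $w_n=-1$. The
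flow on $L^\infty(\cI)=L^\infty(\RR)$ is ergodic, so $g$ is ergodic and conservative. By
\eqref{eq:RN}, $g$ preserves $e^bm$. Since $v_n\ge-1$ everywhere,
$b=\sum_k(v_k+1)\ge U_n+n$. Thus $\int e^bdm\ge e^n/2$ for all $n$, and $g$ is of type
${\rm II}_\infty$.
\end{proof}

\section{Type ${\rm III}_1$ Anosov diffeomorphisms with a given modulus}\label{sec:III1}

In this section $I(\omega)=\infty$. We first show that many weak oscillations add up to a
Gaussian change of the logarithm of the density, at an arbitrarily small cost in the
$C^{1,\omega}$ norm.

\begin{lem}\label{lem:gauss}
Let $g\in\cS$ preserve $e^Um$, and let $S>0$. There are maps $h_l\in\cS$ preserving
measures $e^{U+V_l}m$ such that $\|h_l-g\|_{1,\omega}\to0$ and the law of $(x,V_l(x))$
under $m$ converges weakly to $m\times\mathcal N_S$. Here $\mathcal N_S$ is the normal law
with mean $-S/4$ and variance $S/2$.
\end{lem}

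\begin{proof}
Fix $\eta\in(0,1/2)$. Let $K=K(\eta)$ be as in Lemma~\ref{lem:tower}, and let
$L\ge2\fa^2K$ be an integer. Put
\[
N_j=L^j,\quad R_j=e^{2KN_j},\quad\delta_j=R_j^{-\fa},\quad t_j=e^{-2N_{j+1}},\quad
b_j=\min\{\omega(t_j),1/N_j\}.
\]

\textbf{Choice of the amplitudes:} The sequence $b_j$ decreases to $0$, and
$(N_jb_j)\notin\ell^2$ by \eqref{eq:cond}. Let $\hat c_j=\eta N_j(b_j-b_{j+1})\in[0,\eta]$.
Since $\eta N_jb_j=\sum_{i\ge0}L^{-i}\hat c_{j+i}$, Young's inequality shows that
$(\hat c_j)\notin\ell^2$. Let $j_0$ be large in terms of $g$ and $\eta$. We can choose
$c_j\in\{0,\hat c_j\}$ for $j\ge j_0$, only finitely many of them nonzero, such that
\[
c_j=0\ \text{ or }\ c_j\ge1/N_j,\qquad S\le\sum_jc_j^2\le S+\eta^2 .
\]

\textbf{The perturbations:} Start with $g_{j_0-1}=g$ and $\varrho_{j_0-1}=e^U$. Suppose
that $g_{j-1}\in\cS$ preserves $\varrho_{j-1}m$ and that
\begin{equation}\label{eq:size}
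\|g_{j-1}^{\pm1}\|_5,\ \|\varrho_{j-1}\|_5,\ \|1/\varrho_{j-1}\|_0\le e^{N_j}.
\end{equation}
This is true for $j=j_0$ if $j_0$ is large. If $c_j=0$, change nothing. Otherwise take a
tower $(\tau_j,\Theta_j)$ for $g_{j-1}$ from Lemma~\ref{lem:tower} with $N=N_j$. Apply
Proposition~\ref{prop:pert} to
\[
P_j(x,\theta)=1+c_j\tau_j(x)\cos2\pi\theta,
\]
with $\Gamma=4$, $\epsilon\le c_j/N_j$, $R=R_j$ and $\delta=\delta_j$. This gives $g_j$ and
$\varrho_j=P_j^{\delta_j}\varrho_{j-1}$. Since $\delta_j^{-\fa}\le e^{N_{j+1}}$,
\eqref{eq:size} holds for $j+1$. Since $\delta_j^{1/3}\le N_j^{-2}\le c_j/N_j$,
\[
\|g_j-g_{j-1}\|_1\le C\eta(b_j-b_{j+1}),\qquad\|g_j-g_{j-1}\|_2\le2e^{N_{j+1}},
\]
with $C$ independent of $\eta$. In particular $\|g_j-g\|_1\le C\eta/N_{j_0}$, so
$g_j\in\cS$. Let $h$ be the last of the $g_j$, and $e^{U+V}$ the last of the $\varrho_j$.

\textbf{The modulus:} Consider two points at distance $t$. For the terms with $t_j\le t$
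we use the $C^1$ bound. They contribute at most $C\eta\omega(t)$ to the oscillation of
$Dh-Dg$, because the sum telescopes. For $t_j>t$ and $c_j\ne0$ we use the $C^2$ bound,
together with
\[
t\le t_j\,\omega(t)/\omega(t_j),\qquad\omega(t_j)\ge c_j/N_j\ge N_j^{-2}.
\]
These terms contribute at most $C\omega(t)\sum_{j\ge j_0}N_j^2e^{-N_{j+1}}$. Hence
$\|h-g\|_{1,\omega}\le C\eta$ if $j_0$ is large.

\textbf{The distribution:} Let $F\in C^1(M)$ and $\xi\in\RR$, and put
$Z_j=\int F\,(e^{-U}\varrho_j)^{i\xi}dm$. The implied constants below may depend on
$F,\xi,U,S$, but not on $\eta$ or $j$. For $0\le c\le1/2$,
\[
\int_\TT(1+c\cos2\pi\theta)^{i\xi}d\theta=1-\tfrac14c^2(\xi^2+i\xi)+O(c^3).
\]
If $c_j\ne0$, apply \eqref{eq:avg} to
$G=F\,(e^{-U}\varrho_{j-1})^{i\xi}(P_j^{i\xi}-1)$. We have $\|G\|_1=O(R_j^2)$ and
$\|\bn\|_1=O(R_j^3)$, so the error is $O(1/R_j)$. As $m(\tau_j\ne1)\le\eta$ and
$c_j\le\eta$, we obtain
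\[
Z_j=e^{-c_j^2(\xi^2+i\xi)/4}Z_{j-1}+O(\eta c_j^2+1/R_j).
\]
The exponential factors have modulus at most $1$, and we may assume that
$\sum_{j\ge j_0}1/R_j\le\eta$. Therefore
\[
\int Fe^{i\xi V}dm=e^{-S(\xi^2+i\xi)/4}\int F\,dm+O(\eta).
\]
Letting $\eta\to0$, the lemma follows from L\'evy's continuity theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}(ii)]
Let $\cU$ be the neighborhood of the given diffeomorphism from
Subsection~\ref{ss:anosov}. Let $\mathcal X$ be the intersection of $\cU$ with the
$C^{1,\omega}$ closure of $\cS$. It is an open subset of a complete metric space, and
$\cS$ is dense in it. For $\varphi\in C_c(M\times\RR)$ with $\int\varphi\,d\tilde m=0$, put
\[
\rho(g,\varphi)=\inf_{n\ge1}\ \max_{|z|=1}\
\Bigl\|\frac1n\sum_{k=0}^{n-1}z^k\varphi\circ\tilde g^k\Bigr\|_{L^1}.
\]
For each $\epsilon>0$ the set $\{g\in\mathcal X:\rho(g,\varphi)<\epsilon\}$ is open. We
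claim that it is dense.

Suppose that $h\in\cS$ preserves $e^{U'}m$, and let $\EE$ be the conditional expectation
given $s-U'(x)$. The function $\varphi-\EE\varphi$ is bounded, has compact support, and
has mean zero on every level set of $s-U'(x)$. On each level set $\tilde h$ is mixing.
Expanding the square shows that the above averages of $\varphi-\EE\varphi$ tend to zero in
$L^2$ of each level set, uniformly in $z$. With $\phi=e^s\varphi$, this gives
\[
\rho(h,\varphi)\le\|\EE\varphi\|_{L^1}
=\int_\RR\Bigl|\int_M\phi(x,s+U'(x))\,dm(x)\Bigr|\,ds .
\]
Let $g\in\cS$, and apply this to the maps $h_l$ of Lemma~\ref{lem:gauss}. The map
$(x,v)\mapsto\phi(x,\cdot+U(x)+v)$ into $L^1(\RR)$ is bounded and continuous. Hence
\[
\limsup_l\rho(h_l,\varphi)\le
\Bigl\|\int\bar\phi(\cdot+v)\,d\mathcal N_S(v)\Bigr\|_{L^1(\RR)},\qquad
\bar\phi(s)=\int\phi(x,s+U(x))\,dm(x).
\]
Since $\int\bar\phi\,ds=0$, the right hand side tends to $0$ as $S\to\infty$. This proves
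the claim.

By Baire's theorem, there is a dense set of $g\in\mathcal X$ such that $\rho(g,\varphi)=0$
for all $\varphi$ in a countable family which is dense among the functions of integral
zero in $L^1(\tilde m)$. Take such a $g$, and let $\Phi\in L^\infty$ satisfy
$\Phi\circ\tilde g=z\Phi$ with $|z|=1$. Then
$\int\Phi\,z^k\varphi\circ\tilde g^k\,d\tilde m=\int\Phi\varphi\,d\tilde m$ for all $k$.
So $\int\Phi\varphi\,d\tilde m=0$ for all $\varphi$ in the family, and $\Phi$ is constant.
Thus $g$ is ergodic, conservative and of stable type ${\rm III}_1$.
\end{proof}

\section{Existence of an invariant measure when $I(\omega)$ is finite}\label{sec:acip}

In this section $I(\omega)<\infty$, and $f$ is a conservative $C^{1,\omega}$ Anosov
diffeomorphism. Constants may depend on $f$ and $\omega$.

Every point is nonwandering, so $f$ is topologically mixing. Fix a Markov partition whose
rectangles have diameter less than a third of an expansivity constant of $f$. It gives a
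mixing topological Markov shift $(\Sigma,\sigma)$ and a semiconjugacy $\pi:\Sigma\to M$
\cite{Bo}. For a measure $\nu$ on $\Sigma$ and intervals $I,J\subset\ZZ$, we write
$\nu(x_I)$ for the measure of the cylinder of $x$ on $I$, and $\nu(x_I\mid x_J)$ for the
conditional probability. Let $\var_n\psi$ be the supremum of $|\psi(x)-\psi(x')|$ over
pairs which agree on $(-n,n)$. Put
\[
\psi^u=-\log|\det Df|_{E^u}|\circ\pi,\qquad\psi^s=\log|\det Df|_{E^s}|\circ\pi .
\]

\subsection{The volume of cylinders for smooth approximations}

Bounded distortion is not available for $f$, so we approximate it. Mollification at scale
$\delta_j=e^{-2^j}$ gives, for large $j$, maps $f_j\in\cU$ of class $C^\infty$ with
$\|f_j-f\|_0\le C\delta_j$ and $\|f_j-f\|_1\le C\omega(\delta_j)$, such that $Df_j$ has
modulus of continuity $C\omega_j$, where
\[
\omega_j(t)=\min\{\omega(t),\,t\,\omega(\delta_j)/\delta_j\}.
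\]
The map $\pi_j=h_{f_j}\circ\pi$ codes $f_j$ by a Markov partition, and
$\|\pi_j-\pi\|_0\le C\delta_j$. As $f_j$ is smooth, the boundary of this partition has zero
volume. So $m$-a.e.\ point has a unique $\pi_j$-preimage, and $m$ has a unique lift $\nu_j$
to $\Sigma$.

Define $\psi_j^u,\psi_j^s$ from $f_j$ and $\pi_j$ as above, and let
$\phi_j=\log f_j'\circ\pi_j$. There is $\vartheta\in(0,1)$ such that
\begin{equation}\label{eq:var}
\var_n\psi_j^u,\ \var_n\psi_j^s,\ \var_n\phi_j\le C\omega_j(\vartheta^n),\qquad
|\psi_j^u-\psi^u|,\ |\psi_j^s-\psi^s|\le C\omega(\delta_j).
\end{equation}
Indeed, if $x,x'$ agree on $(-n,n)$, the $f_j$-orbits of $\pi_jx$ and $\pi_jx'$ stay within
$C\vartheta^n$ at times $|k|\le n/2$. The derivatives along them differ by at most
$C\omega_j(\vartheta^n)$. The action on subspaces in the unstable cone is a uniform
contraction, so the two unstable spaces differ by at most
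$C\omega_j(\vartheta^n)+C\vartheta^n\le C\omega_j(\vartheta^n)$. The same holds for the
stable spaces. The second part of \eqref{eq:var} follows in the same way, by comparing the
$f_j$-orbit of $\pi_jx$ with the $f$-orbit of $\pi x$.

Put $\Omega_j(n)=\sum_{k\ge n}\omega_j(\vartheta^k)$. After at most $C2^j$ terms this series
is geometric. Also $k\,\omega(\vartheta^k)\to0$, by \eqref{eq:cond} and monotonicity. Hence
\begin{equation}\label{eq:Omega}
\Omega_j(n)\le C2^j\omega(\vartheta^n),\qquad\Omega_j(0)=o(j).
\end{equation}

\begin{lem}\label{lem:cyl}
The following hold for all large $j$ and all $x\in\Sigma$.
\begin{enumerate}
\item[(i)] For $a,b\ge1$,
\[
\log\nu_j(x_{[-a,b)})=\sum_{k=-a}^{-1}\psi_j^s(\sigma^kx)
+\sum_{k=0}^{b-1}\psi_j^u(\sigma^kx)\pm C\Omega_j(0).
\]
\item[(ii)] For even $N\ge2$ there are positive functions $q^+,q^-$ of words of length $2N$,
depending on $j$ and $N$, such that for all $t\ge N$ and $a\ge1$,
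\begin{align*}
\nu_j(x_{[t,t+N)}\mid x_{[-a,t)})&=e^{\pm C\Omega_j(N/2)}\,q^+(x_{[t-N,t+N)}),\\
\nu_j(x_{[-t-N,-t)}\mid x_{[-t,a)})&=e^{\pm C\Omega_j(N/2)}\,q^-(x_{[-t-N,-t+N)}).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
We use the absolute continuity of the foliations of a $C^2$ Anosov diffeomorphism $g$, see
\cite{AS} and \cite[Chapter III]{Ma}, in the following form. Write
$J^u=|\det Dg|_{E^u}|$ and $J^\perp=g'/J^u$. The stable holonomy $z\mapsto z'$ between
local unstable manifolds has Jacobian $\prod_{k\ge0}J^u(g^kz)/J^u(g^kz')$. The conditional
measures of $m$ on the unstable plaques of a rectangle have densities with respect to leaf
volume, and the ratio of the values of such a density at $z$ and $z'$ is
$\prod_{k\ge1}J^\perp(g^{-k}z)/J^\perp(g^{-k}z')$.

For $t\ge1$ let $\vol(x,t)$ be the leaf volume of
$\pi_j\{x':x'_{(-\infty,t)}=x_{(-\infty,t)}\}$, which is part of an unstable plaque of
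$f_j$. By \eqref{eq:var},
\begin{align}
\nu_j(x_{[t,t')}\mid x_{(-\infty,t)})&=e^{\pm C\Omega_j(t)}\vol(x,t')/\vol(x,t)
&&(1\le t<t'),\label{eq:v1}\\
\vol(x,t)&=e^{\pm C\Omega_j(t-s)}e^{\sum_{k=0}^{s-1}\psi_j^u(\sigma^kx)}
\vol(\sigma^sx,t-s)&&(0\le s<t),\label{eq:v2}\\
\vol(x',t)&=e^{\pm C\Omega_j(n)}\vol(x,t)&&(x'=x\text{ on }[-n,t),\ n\ge0).\label{eq:v3}
\end{align}
Here \eqref{eq:v1} holds for almost every past and all its continuations, by the formula
for the densities. Equation \eqref{eq:v2} is the change of variables under $f_j^s$, and
\eqref{eq:v3} follows from the holonomy formula.

(i) The plaques have uniformly bounded volume. Since $h_{f_j}\to{\rm id}$, each rectangle
of $f_j$ contains a ball of fixed radius, and hence some plaque of volume bounded below.
By \eqref{eq:v3}, $\vol(x,1)=e^{\pm C\Omega_j(0)}$ for all $x$. Now \eqref{eq:v1} and
\eqref{eq:v2} give
\[
\log\nu_j(x_{[1,b)}\mid x_{(-\infty,0]})=\sum_{k=0}^{b-1}\psi_j^u(\sigma^kx)
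\pm C\Omega_j(0).
\]
The sum varies by at most $C\Omega_j(0)$ on the cylinder of $x_{[0,b)}$. By averaging, the
same estimate holds for $\nu_j(x_{[1,b)}\mid x_{[-a,0]})$. Applying the argument to
$f_j^{-1}$ estimates $\nu_j(x_{[-a,0)}\mid x_0)$ in terms of $\psi_j^s$. As $\nu_j(x_0)$ is
bounded below, (i) follows.

(ii) Put $s=t-N/2$. By \eqref{eq:v1} and \eqref{eq:v2},
\[
\nu_j(x_{[t,t+N)}\mid x_{(-\infty,t)})
=e^{\pm C\Omega_j(N/2)}\,\frac{\vol(\sigma^sx,3N/2)}{\vol(\sigma^sx,N/2)}.
\]
By \eqref{eq:v3}, the word $x_{[t-N,t+N)}$ determines this quotient up to a factor
$e^{\pm C\Omega_j(N/2)}$, independently of $t$. Averaging over $x_{(-\infty,-a)}$ gives the
first formula. The second is the same statement for $f_j^{-1}$.
\end{proof}

\subsection{Passing to the limit}

\begin{lem}\label{lem:compare}
There is $c>0$ such that $\nu_{j+1}(x_I)=e^{\pm4^{-j}}\nu_j(x_I)$ for all large $j$, all
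$x\in\Sigma$ and all intervals $I\subset[-c2^j,c2^j]$.
\end{lem}

\begin{proof}
It suffices to treat $I=[-\ell,\ell]$, where $\ell=\lceil c2^j\rceil$. Let $E$ be a
cylinder on $I$. Let $\mathbf w$ be a long central word in the code of an interior point of
a rectangle. There is $r>0$, less than a third of the expansivity constant, such that
whenever $\mathbf w$ occurs in $x$ with center $s$, the point $f^s\pi x$ is at distance
more than $r$ from all rectangles except the one labelled $x_s$.

Call $x\in E$ \emph{good} if $\mathbf w$ occurs both in $x_{[-2\ell,-\ell)}$ and in
$x_{(\ell,2\ell]}$. As $\Sigma$ is mixing, there is $p$ such that every word can be
extended, on either side, by $p$ symbols which contain $\mathbf w$. By
Lemma~\ref{lem:cyl}(i), such an extension of a cylinder whose coordinates include $I$ has
conditional probability at least $e^{-C\Omega_j(0)}=e^{-o(j)}$. So for large $j$ the
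conditional $\nu_j$-probability that a point of $E$ is not good is at most
\[
2(1-e^{-o(j)})^{\lfloor\ell/p\rfloor}\le5^{-j}.
\]

Let $x$ be good, and suppose that $\pi_{j+1}x'=\pi_jx$. We claim that $x'\in E$. We have
$d(\pi x,\pi x')\le C\delta_j$. If $c$ is small, then
$d(f^k\pi x,f^k\pi x')\le C\Lambda^{2\ell}\delta_j<r$ for $|k|\le2\ell$. Hence $x$ and $x'$
agree at the centers $s<-\ell$ and $s'>\ell$ of the two occurrences of $\mathbf w$. We now
use Bowen's splicing argument. Choose $z\in\Sigma$ which agrees with $x$ on $[s,s']$ and is
the only preimage of $\pi z$; this is possible because $\nu_j$ has full support. Let
$z'\in\Sigma$ be obtained from $z$ by substituting $x'_{[s,s']}$. The orbits of $\pi z$ and
$\pi z'$ stay within the expansivity constant at all times. So $\pi z=\pi z'$ and $z=z'$,
which proves the claim.

It follows that $\nu_{j+1}(E)\ge(1-5^{-j})\nu_j(E)$. The same argument applies with the two
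measures interchanged.
\end{proof}

Consequently $\nu_j$ converges weakly to a fully supported measure $\nu$. Since
$\pi_j\to\pi$ uniformly, $\pi_*\nu=m$. Let $N$ be a large power of $2$, and let $j$ be the
least integer with $c2^j\ge4N$. On cylinders within $[-4N,4N]$ we have
$\nu=e^{\pm CN^{-2}}\nu_j$. From Lemma~\ref{lem:cyl}(i), \eqref{eq:var} and
\eqref{eq:Omega} we get, for $1\le a,b\le4N$,
\begin{equation}\label{eq:gibbs}
\log\nu(x_{[-a,b)})=\sum_{k=-a}^{-1}\psi^s(\sigma^kx)+\sum_{k=0}^{b-1}\psi^u(\sigma^kx)
\pm C\log N .
\end{equation}
From Lemma~\ref{lem:cyl}(ii) we get, for $N\le t\le3N$ and $1\le a\le4N$,
\begin{equation}\label{eq:markov}
\begin{split}
\nu(x_{[t,t+N)}\mid x_{[-a,t)})&=e^{\pm\gamma_N}q_N^+(x_{[t-N,t+N)}),\\
\nu(x_{[-t-N,-t)}\mid x_{[-t,a)})&=e^{\pm\gamma_N}q_N^-(x_{[-t-N,-t+N)}),
\end{split}
\end{equation}
where $\gamma_N=C(N\omega(\vartheta^{N/2})+N^{-2})$. By \eqref{eq:cond},
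\begin{equation}\label{eq:l2}
\sum_{N\text{ a power of }2}\gamma_N^2<\infty .
\end{equation}

\subsection{The entropy estimate}

Conservativity provides the candidate for the invariant measure.

\begin{lem}\label{lem:eq}
There is a $\sigma$-invariant probability measure $\mu$ with
$2h(\mu)+\int(\psi^u+\psi^s)\,d\mu\ge0$.
\end{lem}

\begin{proof}
Let $\psi=(\psi^u+\psi^s)/2$, and write $S_n$ for Birkhoff sums. The angle between $E^s$
and $E^u$ is bounded below, so $\log(f^n)'\circ\pi=S_n(\psi^s-\psi^u)\pm C$. By
\eqref{eq:gibbs},
\[
\int\sqrt{(f^n)'}\,dm\le Cn^C\sum_E\,\sup_Ee^{S_n\psi},
\]
where $E$ runs over the cylinders on $[0,n)$. If the pressure of $\psi$ were negative,
these integrals would be summable. Then $\sum_n(f^n)'<\infty$ a.e., contrary to Hopf's
criterion. So the pressure is nonnegative, and any equilibrium state of the continuous
function $\psi$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}(i)]
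Let $\mu$ be as in Lemma~\ref{lem:eq}. For adjacent finite intervals $I$ and $J$ put
\[
\HH(I)=\int\log\frac{\mu(x_I)}{\nu(x_I)}\,d\mu,\qquad
\HH(I\mid J)=\HH(I\cup J)-\HH(J).
\]
Thus $\HH(I\mid J)$ is the $\mu$-average of the relative entropy of the two conditional
laws of $x_I$ given $x_J$, and it is nonnegative. Below, $N$ runs over large powers of $2$.
The entropy of $\mu$ on words of length $2N$ is at least $2Nh(\mu)$. So by
\eqref{eq:gibbs} and Lemma~\ref{lem:eq},
\begin{equation}\label{eq:apriori}
\HH([-N,N))\le-2Nh(\mu)-N\int(\psi^u+\psi^s)\,d\mu+C\log N\le C\log N .
\end{equation}
We will improve this to a uniform bound. Put
\[
A_N^-=\HH\bigl([-2N,-N)\mid[-N,N)\bigr),\qquad A_N^+=\HH\bigl([N,2N)\mid[-2N,N)\bigr),
\]
so that
\begin{equation}\label{eq:chain}
\HH([-2N,2N))=\HH([-N,N))+A_N^-+A_N^+ .
\end{equation}

Splitting the block $[2N,4N)$ in two, we have
\[
A_{2N}^+=\sum_{t\in\{2N,3N\}}\HH\bigl([t,t+N)\mid[-4N,t)\bigr).
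\]
Fix one of these $t$ and a word $x_{[-4N,t)}$. Let $p$ and $q'$ be the conditional laws of
the next $N$ symbols under $\mu$ and under $\nu$. Let $q$ be the conditional law under
$\nu$ of the symbols on $[N,2N)$, given that the word on $[-2N,N)$ is $x_{[t-3N,t)}$. By
\eqref{eq:markov}, $q'=e^{\pm2\gamma_N}q$. So Lemma~\ref{lem:KL} gives
\[
\HH(p\|q')\ge\tfrac34\HH(p\|q)-8\gamma_N^2 .
\]
The vector $q$ depends only on $x_{[t-3N,t)}$. By convexity, the $\mu$-average of
$\HH(p\|q)$ does not increase if we replace $p$ by the conditional law given
$x_{[t-3N,t)}$ alone. Since $\mu$ is shift invariant, the average then equals $A_N^+$.
Adding the two values of $t$, we obtain
\[
A_{2N}^+\ge\tfrac32A_N^+-16\gamma_N^2 .
\]
The same inequality holds for $A^-$. Indeed, $A_{2N}^-$ is the sum over $t\in\{2N,3N\}$ of
$\HH([-t-N,-t)\mid[-t,2N))$. We compare each term with $A_N^-$ by the second line of
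\eqref{eq:markov}, keeping only the conditioning on $x_{[-t,-t+2N)}$.

Iterating these inequalities gives, for every $k\ge1$,
\[
A_N^\pm\le\Bigl(\frac23\Bigr)^kA^\pm_{2^kN}
+16\sum_{i=0}^{k-1}\Bigl(\frac23\Bigr)^{i+1}\gamma_{2^iN}^2 .
\]
By \eqref{eq:apriori} and \eqref{eq:chain}, the first term tends to $0$ as $k\to\infty$.
Hence $\sum_NA_N^\pm\le32\sum_N\gamma_N^2$, which is finite by \eqref{eq:l2}. By
\eqref{eq:chain}, $\sup_N\HH([-N,N))<\infty$. The $\nu$-martingale
$\mu(x_{[-N,N)})/\nu(x_{[-N,N)})$ is therefore bounded in $L\log L$, so it is uniformly
integrable and $\mu\ll\nu$. Thus $\pi_*\mu$ is an $f$-invariant probability measure which
is absolutely continuous with respect to $\pi_*\nu=m$.
\end{proof}

\section*{Appendix: Proof of Lemma~\ref{lem:flow}}

For a real cocycle $\alpha$ on a countable nonsingular equivalence relation, consider the
bounded functions which are invariant under $(z,s)\sim(z',s+\alpha(z,z'))$. We call the
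translation action on these functions the \emph{flow of $\alpha$}. It is unchanged when a
coboundary is added to $\alpha$. For an ergodic relation, it is also unchanged by
restriction to a set of positive measure.

Let $T_1$ be a type ${\rm III}_1$ transformation of a space $X_1$. Let $\ZZ^2$ act on
$X\times X_1\times\RR$ by the Maharam extensions of $T^k\times T_1^l$. This action is free
and measure preserving. Give the element $(k,l)$ the cocycle value $\alpha=-\log(T^k)'(x)$.
The element $(0,1)$ acts as ${\rm id}\times\tilde T_1$ and has $\alpha=0$, and
$\tilde T_1$ is ergodic. It follows that the action is ergodic, and that the flow of
$\alpha$ is the associated flow of $T$.

Restrict the orbit relation to $X\times X_1\times[0,1]$. The restriction is ergodic, is
hyperfinite \cite{CFW}, and preserves a finite nonatomic measure. By Dye's theorem we may
identify it with the tail relation on $\{0,1\}^\NN$ with the uniform product measure.

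Let $z^{(l)}$ be the point $z$ with its first $l$ coordinates replaced by $0$, and put
$b_l(z)=\alpha(z^{(l)},z)$. If $z$ and $z'$ differ only in the first $l$ coordinates, then
$\alpha(z,z')=b_l(z')-b_l(z)$. For $l<l'$, the function
$b_{l'}(z)-b_l(z)=\alpha(z^{(l')},z^{(l)})$ does not depend on the first $l$ coordinates.

Put $l_0=0$ and $l_1=1$. Given $l_{n-1}<l_n$, choose $l_{n+1}>l_n$ and a function $w_n$ of
the coordinates in $(l_{n-1},l_{n+1}]$ such that
\[
u_n:=b_{l_n}-b_{l_{n-1}}-w_n
\]
satisfies $|u_n|\le2^{-n}$ off a set of measure $2^{-n}$. Then $u=\sum u_n$ converges
a.e. Let $y_n$ be the block of coordinates in $(l_{n-1},l_n]$, and $Y_n$ its set of values.
If $z$ and $z'$ differ only in $y_1,\dots,y_n$, then $u_k(z)=u_k(z')$ for $k>n$, and so
\[
\alpha(z,z')=W_n(z')-W_n(z)+u(z')-u(z).
\]
Remove the coboundary of $u$. For the resulting cocycle, the functions invariant under
changes of $y_1,\dots,y_n$ are exactly the $\cG_n$-measurable ones. Hence the flow of
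$\alpha$ is the translation flow on $L^\infty(\cI)$. \qed

\end{document}
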